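\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hS}{\widehat{\mathcal{S}}}
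\newcommand{\sCM}{\underline{\operatorname{CM}}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Geodesics and Cohen-Macaulay modules over degenerate cusps]{Homological mirror symmetry of indecomposable Cohen-Macaulay modules\\ for all degenerate cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cho, Jeong, Kim and Rho matched Cohen-Macaulay modules over $xyz=0$ with closed geodesics on a pair of pants. They conjectured the same for every degenerate cusp whose mirror is a hyperbolic orbi-surface. We prove this conjecture, for local systems of all ranks, and give an explicit matrix factorization for each closed geodesic.

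We also remove the hypothesis on the mirror. To an arbitrary degenerate cusp we attach a punctured hyperbolic surface with a mapping class, and we classify all indecomposable maximal Cohen-Macaulay modules by geodesic arcs and by periodic geodesics with local systems. The mapping class is pseudo-Anosov exactly when the embedding dimension is at least five. The modules that are locally free on the punctured spectrum then correspond, up to even syzygies, to local systems on the closed geodesics of rotation number zero in a hyperbolic $3$-manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Degenerate cusps are the non-isolated Gorenstein surface singularities obtained by gluing cyclic quotient singularities in a cycle. They occur in every embedding dimension $e\ge3$. Those with $e=3$ are the hypersurfaces
\begin{equation}\label{eq:T}
T_{p,q,\infty}:\quad W=x^p+y^q-xyz,\qquad 2\le p\le q\le\infty,\quad (p,q)\ne(2,2),
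\end{equation}
where $x^\infty=y^\infty=0$. Burban and Drozd \cite{BD} proved that every degenerate cusp has tame Cohen-Macaulay representation type. Its indecomposable maximal Cohen-Macaulay (MCM) modules are \emph{bands}, which are locally free on the punctured spectrum, or \emph{strings}, which are not. We work over $\C$, and ``locally free'' always refers to the punctured spectrum.

The mirror of $xyz$ is a pair of pants \cite{AAEKO}. Using the localized mirror functor \cite{CHL}, Cho, Jeong, Kim and Rho \cite{CJKR} matched the bands of multiplicity one over $xyz$ with closed geodesics carrying a flat line bundle. Cho and Rho \cite{CR} extended this to all multiplicities. The paper \cite{CJKR} also treats the modules of rank one over $T_{2,3,\infty}$, and it conjectures that the correspondence holds for every degenerate cusp whose mirror is a hyperbolic orbi-surface.

Such a mirror can exist only for $e=3$. Indeed, the Floer cohomology groups of two closed curves have dimension bounded independently of the degree, while the Betti numbers of the residue field are bounded only over a hypersurface. So there are two questions. Is the conjecture true, and what replaces it when $e\ge4$? We answer both.

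Let $\hA$ be any degenerate cusp. We write it as the completion of a graded ring $A$ for which theorems of Orlov \cite{Or} and Lekili-Polishchuk \cite{LP} give an equivalence
\begin{equation}\label{eq:hms}
\sCM^{\Z}(A)\simeq\cW(F).
\end{equation}
Here $\cW(F)$ is the wrapped Fukaya category of a graded punctured hyperbolic surface $F=\HH/\Gamma$. We call this a \emph{mirror model} of $\hA$. The degree shift determines a mapping class $f$ of $F$. The fundamental group $G=\Gamma\rtimes\Z$ of its mapping torus $\cM$ acts on the space $\cS$ of graded geodesics in $\HH$.

A point $\ell\in\cS$ is an \emph{arc} if both its ends are cusps, and it is \emph{periodic} if its stabilizer $G_\ell$ is non-trivial. In the latter case $G_\ell\cong\Z$, and a \emph{local system} on $\ell$ is a finite-dimensional representation of $G_\ell$. We write $\ell\prec\ell'$ if the two geodesics cross in degree zero.

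\begin{thm}\label{thm:main}
Let $\hA$ be a degenerate cusp, with any mirror model.
\begin{enumerate}
\item There is a bijection $(\ell,V)\mapsto M(\ell,V)$ from $G$-orbits of periodic geodesics with an indecomposable local system to indecomposable non-free MCM $\hA$-modules that are locally free.
\item The equivalence \eqref{eq:hms} induces a bijection $X\mapsto M(X)$ from $G$-orbits of arcs to indecomposable MCM $\hA$-modules that are not locally free.
\item We have $\dim\sHom_{\hA}\big(M(X),M(\ell,V)\big)=\dim V\cdot\#\{\ell'\in G\ell: X\prec\ell'\}$.
\end{enumerate}
Modules and local systems are taken up to isomorphism.
\end{thm}

For a hypersurface we construct a model in which $f$ has finite order and $F/\langle f\rangle$ is the orbifold sphere $\PP^1_{p,q,\infty}$. This proves the conjecture.

\begin{thm}\label{thm:hyp}
Let $\hA=\C[[x,y,z]]/(W)$ with $W$ as in \eqref{eq:T}. Under homological mirror symmetry, the indecomposable non-free MCM $\hA$-modules correspond bijectively to the following objects on the hyperbolic orbifold $\PP^1_{p,q,\infty}$:
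\begin{enumerate}
\item oriented primitive closed geodesics with an indecomposable local system, for the locally free modules;
\item oriented geodesics from a cusp to a cusp, for the other modules.
\end{enumerate}
The matrix factorization of a closed geodesic is given by \eqref{eq:partial} and \eqref{eq:can}.
\end{thm}

The formula has no exceptional cases. In higher embedding dimension the orbi-surface is replaced by the $3$-manifold $\cM$. The action on $\cS$ gives each conjugacy class of $G$ a real rotation number (Section \ref{sec:geodesics}).

\begin{thm}\label{thm:high}
If $e=4$, then $f$ is reducible and has infinite order. If $e\ge5$, then $f$ is pseudo-Anosov, so $\cM$ is a hyperbolic $3$-manifold of finite volume. In this case the $\Omega^2$-orbits of indecomposable non-free locally free MCM modules correspond bijectively to the oriented primitive closed geodesics of $\cM$ with rotation number zero, equipped with an indecomposable local system.
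\end{thm}

The main difficulty is that a band need not be gradable, so \eqref{eq:hms} does not see it. We unroll a module $M$ to the infinitely generated graded module $M[s^{\pm1}]$, which splits into complete geodesics by a theorem of Crawley-Boevey \cite{CB}. Two further facts are needed. Finite generation of stable Hom modules forces $G$ to act discretely on arcs (Proposition \ref{prop:finite}). The splitting can also be made compatible with the degree shift (Lemma \ref{lem:split}), and this recovers the local system.

Several of the tools have a history. The relation between graded and ungraded singularity categories is studied in \cite{KMV}. Building modules from infinite objects with cyclic stabilizer comes from the covering theory of Dowbor and Skowro\'nski \cite{DS}; see \cite{Wi} for the quotient of a gentle derived category by the suspension. The strip $\cS$ is familiar from continuous cluster categories \cite{IT} and from Anosov flows \cite{Fe}. Autoequivalences of $\cW(F)$ were determined by Opper \cite{Op}, and we include a proof of the part we need.

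\begin{remark}
Our mirror functors use the combinatorial Fukaya category of \cite{HKK}. We do not redo the polygon counts of the localized mirror functor, and we give no conversion formula to the band words of \cite{BD}. We also do not discuss how $\cM$ depends on the model. The classification in \cite{BD} enters only in the proof of Theorem \ref{thm:main}(2), through the countability of strings.
\end{remark}

The paper is organized as follows. Sections \ref{sec:alg} and \ref{sec:geo} contain the preliminaries. Section \ref{sec:mon} studies the group $G$. Theorems \ref{thm:main}, \ref{thm:hyp} and \ref{thm:high} are proved in Sections \ref{sec:corr}, \ref{sec:T} and \ref{sec:high}. Two technical propositions on $\cW(F)$ are proved in the appendices.

\section{Preliminaries on Algebra}\label{sec:alg}

\subsection{Degenerate cusps}
Let $\sigma_1,\dots,\sigma_t\subset\R^2$, $t\ge1$, be two-dimensional strictly convex rational cones, each with an ordering of its two boundary rays. Put $R_i=\C[\sigma_i\cap\Z^2]$. Killing the monomials off a boundary ray gives a surjection $R_i\to\C[z]$. Define
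\begin{equation}\label{eq:A}
A=\Big\{(f_i)\in\prod_{i\in\Z/t}R_i \ :\ f_i|_{\text{second ray}}=f_{i+1}|_{\text{first ray}}\ \text{ for all } i\Big\}.
\end{equation}
Let $\fm$ be the ideal of the origin and $k=A/\fm$. The \emph{degenerate cusps} are the completions $\hA$ of these rings at $\fm$; see \cite{SB,BD}. We use the following known facts.
\begin{itemize}
\item[(D1)] The ring $\hA$ is Gorenstein, and its singular locus has $t$ smooth branches. Its embedding dimension $e$ is the maximum of $3$ and its multiplicity. If $e=3$, it is one of the hypersurfaces \eqref{eq:T} \cite{SB,LR}.
\item[(D2)] Up to isomorphism there are only countably many indecomposable MCM $\hA$-modules that are not locally free, namely the strings \cite[Introduction, Results B and D]{BD}.
\end{itemize}

A \emph{balloon ring} \cite{LP} is a cycle of orbifold projective lines, with stacky structure only at the nodes, such that each node is locally $[\{uv=0\}/\mu_r]$ with $\mu_r$ acting faithfully on both branches.

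\begin{lemma}\label{lem:grading}
The ring \eqref{eq:A} has a positive grading of $a$-invariant zero such that the stack $\cX=[(\Spec A\setminus\{\fm\})/\mathbb G_m]$ is a balloon ring.
\end{lemma}

\begin{proof}
We may move each cone by a lattice automorphism. A shear fixing its first ray makes a cone as thin as we like. So we can place the cones side by side, with $\sigma_i$ spanned by primitive vectors $w_{i-1},w_i$, in such a way that their union is strictly convex. Let $\nu:\Z^2\to\Z$ be the surjection with $\nu(w_0)=\nu(w_t)>0$. It is positive on all the cones and defines a grading of $A$.

Inverting the monomial $z$ of $w_i$ in an adjacent ring $R_j$ gives $\C[z^{\pm1},u]$. Since $\nu$ is surjective, $\deg u$ is prime to $r_i=\nu(w_i)$. Hence $\cX$ is a balloon ring with stabilizers $\mu_{r_i}$.

There is an exact sequence $0\to\bigoplus\omega_{R_i}\to A\to A'\to0$, where $\Spec A'$ is a union of $t$ coordinate axes. Thus $H^2_\fm(A)$ is the cokernel of $H^1_\fm(A')\to\bigoplus H^2_\fm(\omega_{R_i})$. The target vanishes in positive degrees. In degree zero the source and target have dimensions $t-1$ and $t$. So the top degree of $H^2_\fm(A)$ is zero.
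\end{proof}

\subsection{Mirror models}
Write $\cC=\sCM^\Z(A)$ for the stable category of graded MCM modules, and $\tau$ for the degree shift $(1)$.

\begin{defn}
A \emph{mirror model} of $\hA$ is a positively graded Gorenstein algebra $A$ of $a$-invariant zero with completion $\hA$, together with a quasi-equivalence $\cC\simeq\cW(F)$. Here $F$ is a connected punctured surface of finite type with $\chi(F)<0$ and a line field, and $\cW(F)$ is its split-closed derived wrapped Fukaya category.
\end{defn}

If the $a$-invariant is zero, Orlov's theorem \cite{Or} gives $\cC\simeq D^b(\coh\cX)$. For a balloon ring, \cite[Theorem B]{LP} gives $D^b(\coh\cX)\simeq\cW(F)$ with $F$ a graded punctured surface of genus at least one. By Lemma \ref{lem:grading}, \emph{every degenerate cusp has a mirror model}. For example, for the cone over a cycle of $n\geq3$ lines spanning $\PP^{n-1}$ we have $e=n$, and $F$ can be taken to be a torus with $n$ punctures. From now on we fix a model.

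\begin{lemma}\label{lem:P}
For $X,Y\in\cC$, the spaces $\Hom^n(X,Y)$ are finite-dimensional and vanish for $n\ll0$. An object $Z$ is locally free if and only if $\Hom^*(X,Z)$ is finite-dimensional for all $X$. In that case $\Hom^*(Z,X)$ is finite-dimensional as well.
\end{lemma}

\begin{proof}
Orlov's equivalence comes from a subcategory of the derived category of graded modules that maps equivalently to both $\cC$ and $D^b(\coh\cX)$. So locally free objects correspond to perfect complexes. The assertions hold on the proper Gorenstein Deligne-Mumford stack $\cX$, where a complex is perfect exactly when it has finite injective dimension.
\end{proof}

\subsection{Large stable categories}
Let $\cT$ and $\cT^\Z$ be the stable categories of all, respectively all graded, Gorenstein projective $A$-modules. They are compactly generated by the finitely generated MCM modules \cite{Ch}. In particular $\cT^\Z$ is the derived category of modules over $\cW(F)$. Completion identifies $\thick(k)\subset\cT$ with the stable category of locally free MCM $\hA$-modules \cite[Appendix A]{KMV}.

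Let $\pi_!:\cT^\Z\to\cT$ forget the grading. Its right adjoint is $\pi^*M=M[s^{\pm1}]$, on which $a\in A_j$ acts as $as^j$. We have
\[
\pi_!\tau=\pi_!,\qquad\tau\pi^*=\pi^*,\qquad\pi^*\pi_!=\bigoplus_{j\in\Z}\tau^j .
\]
Since $M$ is the cone of $s-1$ on $\pi_!\pi^*M$, the functor $\pi^*$ detects isomorphisms. Hence $\pi_!\cC$ is a set of compact generators of $\cT$.

\begin{lemma}\label{lem:compact}
An object $M\in\cT$ lies in $\thick(k)$ if and only if, for all $X\in\cC$, the space $\Hom(\pi_!X,M)$ is finite-dimensional and killed by a power of $\fm$.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, the condition passes from $\pi_!\cC$ to all compact objects. Identify $\cT$ with the homotopy category of acyclic complexes of injective modules \cite{IK}, and represent $M$ by a homotopically minimal complex $I$ \cite[Appendix B]{Kr}. For a prime $\fp$, the complex $\Hom_A(A/\fp,I)_\fp$ has zero differential. The hypothesis therefore shows that each $I^i$ is a finite sum of copies of the injective hull of $k$.

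The Matlis dual $Q$ of $I$ is an acyclic complex of finite free $\hA$-modules. For each prime $\fp$ of a singular branch, $Q/\fp Q$ has homology of finite length, so $Q$ is contractible at the generic point of that branch. Thus $Q$ is the complete resolution of a locally free MCM module, and lies in the thick subcategory generated by $k$. Matlis duality gives the same for $I$.
\end{proof}

\section{Preliminaries on Geometry}\label{sec:geo}

\subsection{Graded geodesics}\label{sec:geodesics}
Give $F=\HH/\Gamma$ a complete hyperbolic metric of finite area. Identify $\partial\HH$ with $\R/\Z$, and let $P\subset\R$ be the preimage of the set of cusps. Put
\[
\cS=\{(a,b)\in\R^2: a<b<a+1\},\qquad\Sigma(a,b)=(b,a+1).
\]
Then $\cS/\Sigma$ is the space of geodesics in $\HH$, and $\cS/\Sigma^2$ is the space of oriented geodesics. The strip $\cS$ itself is the space of graded geodesics, with shift $\Sigma$. Its points with coordinates in $P$ are the arcs. We write
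\[
(a,b)\prec(c,d)\quad\Longleftrightarrow\quad a<c<b<d<a+1 .
\]

Let $\Aut\cS$ be the group of all lifts to $\cS$ of orientation-preserving homeomorphisms of $\partial\HH$. An element is \emph{even} if it has the form $(a,b)\mapsto(ga,gb)$. Every other element is $\Sigma$ times an even one. If $g^n(a,b)=(a_n,b_n)$, we define the rotation number by $\rot(g)=\lim a_n/n\in\R$. The line field on $F$ lifts $\Gamma$ to a subgroup of $\Aut\cS$.

\subsection{The wrapped Fukaya category}
We use the description of $\cW(F)$ by arc systems \cite[Section 3]{HKK}. The category $\cW(\HH)$ of the universal cover is the union of the categories of finite ideal polygons, which are derived categories of type $A$. Its indecomposable objects are the arcs, $[1]=\Sigma$, and
\begin{equation}\label{eq:hom}
\Hom\big((a,b),(c,d)\big)=\begin{cases}\C& a\le c<b\le d<a+1,\\0&\text{otherwise.}\end{cases}
\end{equation}
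A composite of non-zero morphisms between arcs is non-zero whenever \eqref{eq:hom} allows it. For cusps $a<b<c<a+1$ there is an exact triangle $(a,b)\to(a,c)\to(b,c)$.

The $A_\infty$-category of an ideal triangulation of $F$ is the quotient by $\Gamma$ of that of its lift. On derived categories of modules we therefore have a push-down functor $\rho_!$, with right adjoint $\rho^*$ and $\rho^*\rho_!=\bigoplus_{\gamma\in\Gamma}\gamma$. The objects $\rho_!X$, also called arcs, generate $\cC=\cW(F)$. We often omit $\rho_!$.

The space $\Hom_\cC(X,Y)$ has a basis of morphisms $X\to\gamma Y$ as in \eqref{eq:hom}. Such a morphism is an identity, a \emph{chord} if exactly one coordinate is unchanged, or a \emph{crossing} if $X\prec\gamma Y$. The crossings span an ideal. Two arcs in $F$ have only finitely many crossings in all degrees together.

The powers of a chord making one full turn around a puncture are linearly independent. By Lemma \ref{lem:P}, \emph{a full turn has positive degree}.

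\begin{lemma}\label{lem:cross}
A morphism $X\to Y$ between arcs in $\cC$ factors through a locally free object if and only if it is a linear combination of crossings.
\end{lemma}

\begin{proof}
Let $c\in\End^n(Y)$, $n>0$, be the sum of two chords of the same degree, one at each end of $Y$, each consisting of full turns. For any arc $X'$, composition with $c$ on $\Hom^*(X',Y)$ modulo crossings is injective with finite-dimensional cokernel. So the cone of $c^j$ is locally free by Lemma \ref{lem:P}. A combination of crossings is killed by some $c^j$ for degree reasons, and hence factors through $\Cone(c^j)[-1]$.

Conversely, a morphism through a locally free object $Z$ is killed by some $c^j$, because $\Hom^*(Z,Y)$ is finite-dimensional. It is therefore zero modulo crossings.
\end{proof}

\subsection{Objects attached to complete geodesics}
We need to allow curves that spiral into a puncture in either direction. Enlarge the ordered set $\R$ by a point $a^-$ immediately before each $a\in P$. Let $\hS\supset\cS$ be the set of pairs $\ell=(\xi,\eta)$ in the enlarged set with $\xi<\eta<\xi+1$. The shifts of the pairs $(a^-,a)$ are called \emph{horocycles}.

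Given $\ell$, choose non-decreasing sequences $a_n,b_n\in P$ with $a_n\le\xi<b_n\le\eta<a_n+1$, cofinal among the cusps $\le\xi$ and $\le\eta$ respectively. Define
\[
B_\ell=\operatorname{hocolim}\,(a_n,b_n),\qquad N_\ell=\rho_!B_\ell ,
\]
using non-zero transition maps. Up to isomorphism these objects do not depend on the choices, and $B_X=X$ for an arc $X$. By \eqref{eq:hom},
\begin{equation}\label{eq:B}
\Hom\big((a,b),B_\ell\big)=\begin{cases}\C&a\le\xi<b\le\eta<a+1,\\0&\text{otherwise.}\end{cases}
\end{equation}

For an automorphism $\theta$ of an object $N$, and a finite-dimensional space $V$ with an automorphism $\varphi$, put
\[
N\otimes_\theta V=\Cone\big(\theta\otimes1-1\otimes\varphi:N\otimes V\to N\otimes V\big).
\]
Suppose that the stabilizer $\Gamma_\ell$ is non-trivial. Since full turns have non-zero degree, $\ell$ covers a closed geodesic of $F$. A generator of $\Gamma_\ell$ induces an automorphism $\theta$ of $N_\ell$, defined up to a scalar. The \emph{loop object} $N(\ell,V)=N_\ell\otimes_\theta V$ is this closed curve with the local system $V$. It satisfies $\rho^*N(\ell,V)\cong\bigoplus_{\ell'\in\Gamma\ell}B_{\ell'}\otimes V$.

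Call $N\in\cT^\Z$ \emph{locally finite} if $\dim\Hom(X,N)<\infty$ for all $X\in\cC$.

\begin{prop}\label{prop:dec}
Every locally finite object is a direct sum of objects $N_\ell$ with $\Gamma_\ell=1$ and loop objects $N(\ell,V)$ with $V$ indecomposable. The summands have local endomorphism rings with residue field $\C$, and their multiplicities are unique. Each summand determines $\Gamma\ell$ and $V$. Among these objects the compact ones are the arcs, which are not locally free, and the loop objects, which are.
\end{prop}

\begin{proof}
See Appendix \ref{app:dec}.
\end{proof}

\section{The Monodromy of a Degenerate Cusp}\label{sec:mon}

\begin{prop}\label{prop:auto}
There is $\tilde f\in\Aut\cS$, preserving the arcs and normalizing $\Gamma$, such that $\tau N_\ell\cong N_{\tilde f\ell}$ for all $\ell\in\hS$. It lifts a mapping class $f$ of $F$. Moreover $\tau$ maps the loop objects on $\ell$ bijectively to the loop objects on $\tilde f\ell$.
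\end{prop}

\begin{proof}
See Appendix \ref{app:auto}.
\end{proof}

Let $G=\Gamma\rtimes_{\tilde f}\Z=\pi_1(\cM)$, with projection $\deg:G\to\Z$. This torsion-free group acts on $\cS$ and $\hS$, and $N_{g\ell}\cong\tau^{\deg g}N_\ell$.

A non-zero object of $\cC$ is never isomorphic to a non-trivial degree shift of itself, since it is a finitely generated graded module. As $\Gamma$ acts freely on arcs, \emph{so does $G$}.

\begin{prop}\label{prop:finite}
For arcs $X,Y\in\cS$, only finitely many $g\in G$ satisfy $X\prec gY$. Consequently a compact subset of $\cS$ contains $gY$ for only finitely many $g$.
\end{prop}

\begin{proof}
These elements $g$ give linearly independent crossings in
\[
\bigoplus_j\Hom_\cC(X,\tau^jY)=\sHom_A(X,Y).
\]
By Lemma \ref{lem:cross}, each of them is killed by a power of $\fm$. The $\fm$-power torsion of a finitely generated $A$-module is finite-dimensional, which proves the first claim. The second follows because the open sets $\{\ell: X\prec\ell\}$ cover $\cS$.
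\end{proof}

\begin{lemma}\label{lem:dyn}
Let $1\ne g\in G$ with $\rot(g)=0$. Then $g$ is even. On $\partial\HH$ it has either exactly one fixed point, or exactly two. In the latter case one is attracting, the other is repelling, and neither is a cusp.
\end{lemma}

\begin{proof}
First let $g$ be even. It has fixed points in $\R$, so every orbit in $\R$ has a forward and a backward limit. If two cusps $u<v<u+1$ had different forward limits in $\R/\Z$, then $g^n(u,v)$ would converge in $\cS$, contrary to Proposition \ref{prop:finite}. So all cusps have the same forward limit $\omega^+$ and, likewise, the same backward limit $\omega^-$.

Cusps are dense. Hence the fixed set has empty interior, and each complementary interval runs from $\omega^-$ to $\omega^+$. The fixed set is therefore $\{\omega^+,\omega^-\}$. A fixed cusp would equal both $\omega^+$ and $\omega^-$.

If $g$ were not even, we could apply this to $g^2$. Then $g$ would fix the point $\omega^+$ of $g^2$, which gives $\rot(g)\in\frac12+\Z$, a contradiction.
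\end{proof}

\begin{cor}\label{cor:per}
Let $\ell\in\hS$ have $G_\ell\ne1$, and assume that it is not a horocycle. Then:
\begin{enumerate}
\item $\ell\in\cS$, its ends are not cusps, and $G_\ell\cong\Z$;
\item for each arc $X$, the set $\{\ell'\in G\ell:X\prec\ell'\}$ is finite.
\end{enumerate}
\end{cor}

\begin{proof}
Write $\ell=(\xi,\eta)$. By Lemma \ref{lem:dyn} its ends are not cusps, so $\ell\in\cS$. Each $1\neq h\in G_\ell$ moves both intervals of the circle towards the same end. Choose cusps $u\in(\xi,\eta)$ and $v\in(\eta,\xi+1)$. For $h,h_1,h_2\in G_\ell$, if $hu$ lies between $h_1u$ and $h_2u$, then $hv$ lies between $h_1v$ and $h_2v$. By Proposition \ref{prop:finite} there are finitely many such $h$. So $G_\ell u$ is order-isomorphic to $\Z$, and $G_\ell$ acts on it simply transitively. This proves (1).

Let $g$ be the generator attracting towards $\eta$. For (2) it suffices to count the arcs $hX=(a,b)\prec\ell$ modulo $G_\ell$. We may arrange $gu\le b<g^2u$. Then
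\[
a<\xi<u<b<g^2u<\eta<a+1,
\]
so $hX\prec(u,g^2u)$. Proposition \ref{prop:finite} leaves finitely many possibilities for $h$.
\end{proof}

\section{Mirror Symmetry Correspondence between Modules and Geodesics}\label{sec:corr}

\subsection{Modules arising from geodesics}
Choose one representative $\ell$ in each orbit of periodic geodesics. Let $g$ generate $G_\ell$ and put $m=\deg g$. Choose an isomorphism $\theta:N_\ell\to\tau^mN_\ell$. If $m=0$, take the one induced by $g\in\Gamma_\ell$. In both cases $\theta$ is an automorphism of $\pi_!N_\ell$.

\begin{defn}
For a local system $V$ on $\ell$, put $M(\ell,V)=\pi_!N_\ell\otimes_\theta V\in\cT$.
\end{defn}

If $m=0$, this is $\pi_!N(\ell,V)$. If $m\ne0$, then $\theta$ translates the summands of $\pi^*\pi_!N_\ell=\bigoplus_j\tau^jN_\ell$ by $m$. The map defining the cone becomes split injective under $\pi^*$, and the natural map
\begin{equation}\label{eq:unroll}
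\bigoplus_{0\le j<|m|}\tau^jN_\ell\otimes V\longrightarrow\pi^*M(\ell,V)
\end{equation}
is an isomorphism.

\begin{prop}\label{prop:exist}
The object $M(\ell,V)$ lies in $\thick(k)$, so it defines a locally free MCM $\hA$-module without free summands. For every arc $X$,
\begin{equation}\label{eq:count}
\dim\Hom\big(\pi_!X,M(\ell,V)\big)=\dim V\cdot\#\{\ell'\in G\ell:X\prec\ell'\}.
\end{equation}
\end{prop}

\begin{proof}
For every $m$, the map defining the cone is split injective after applying $\rho^*\pi^*$, and
\[
\rho^*\pi^*M(\ell,V)\cong\bigoplus_{\ell'\in G\ell}B_{\ell'}\otimes V .
\]
Now \eqref{eq:B} gives \eqref{eq:count}, and this number is finite by Corollary \ref{cor:per}. The space on the left is spanned by morphisms induced from maps $X\to B_{\ell'}$. As the ends of $\ell'$ are not cusps, each such map factors through a crossing $X\to Y$. By Lemma \ref{lem:cross} it is killed by a power of $\fm$. Lemma \ref{lem:compact} applies.
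\end{proof}

\subsection{Recovering the local system}
Let $M\in\thick(k)$, so that $\pi^*M$ is locally finite. Let $\ell$ be periodic with $m\ne0$. Then $N_\ell$ is locally finite by Proposition \ref{prop:exist}. Put
\[
\cH=\Hom(\pi_!N_\ell,M)=\Hom(N_\ell,\pi^*M),\qquad E_\ell(M)=\cH/\rad,
\]
where $\rad$ consists of the maps $N_\ell\to\pi^*M$ that are not split injective. Precomposition with $\theta$ makes $\cH$ and $E_\ell(M)$ modules over $\C[\theta^{\pm1}]$. The dimension of $E_\ell(M)$ is the multiplicity of $N_\ell$ in $\pi^*M$. By \eqref{eq:unroll}, the natural equivariant map
\begin{equation}\label{eq:E}
V\longrightarrow E_\ell\big(M(\ell,V)\big)
\end{equation}
is an isomorphism. Another choice of $\theta$ only rescales the holonomy on $E_\ell(M)$.

\begin{lemma}\label{lem:split}
The surjection $\cH\to E_\ell(M)$ has a $\C[\theta^{\pm1}]$-linear section.
\end{lemma}

\begin{proof}
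By Proposition \ref{prop:dec}, $\rho^*\pi^*M=\bigoplus_iB_{\ell_i}$, and each arc maps non-trivially to only finitely many summands. The set of all $\ell_i$ is $G$-invariant, because $\tau\pi^*M\cong\pi^*M$. Writing $B_\ell$ as a homotopy colimit of arcs $X_n$, we obtain
\[
\cH=\varprojlim\Hom(X_n,\rho^*\pi^*M)=\prod_i\cH_i,\qquad\cH_i=\varprojlim\Hom(X_n,B_{\ell_i}),\qquad\dim\cH_i\le1 .
\]
There is no $\varprojlim^1$ term, as all spaces in the system are finite-dimensional.

For a finite set $\mathbf X$ of arcs in $\cC$, let $K(\mathbf X)\subset\cH$ consist of the maps that kill every morphism from a member of $\mathbf X$ to $N_\ell$. This subspace is cut out by the vanishing of finitely many coordinates. Every coordinate occurs for some $\mathbf X$. Hence
\[
\cH^\vee:=\bigcup_{\mathbf X}K(\mathbf X)^\perp=\bigoplus_i\cH_i^*,
\]
and $\cH$ is the linear dual of $\cH^\vee$. The action of $\theta$ sends $K(\mathbf X)$ to $K(\tau^m\mathbf X)$, so it is dual to an action on $\cH^\vee$.

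We determine the torsion submodule of $\cH^\vee$. Let $L(\mathbf X)$ be the set of those $\ell_i$ for which some lift of a member of $\mathbf X$ maps non-trivially to both $B_\ell$ and $B_{\ell_i}$. It is finite, and
\[
K(\mathbf X)^\perp\subset\bigoplus_{\ell_i\in L(\mathbf X)}\cH_i^*,\qquad L(\tau^m\mathbf X)=gL(\mathbf X).
\]
A finite-dimensional submodule lies in some $K(\mathbf X)^\perp$, hence in $K(\tau^{mj}\mathbf X)^\perp$ for all $j$. It therefore involves only geodesics $\ell_i\in\bigcap_jg^jL(\mathbf X)$. Such an $\ell_i$ has a finite $g$-orbit, so $\ell_i=\Sigma^n\ell$ by Lemma \ref{lem:dyn}. By \eqref{eq:B}, no arc maps non-trivially to both $B_\ell$ and $B_{\Sigma^n\ell}$ unless $n=0$. So the torsion submodule has dimension at most
\[
\#\{i:\ell_i=\ell\}=\dim E_\ell(M).
\]

On the other hand, $K(\{X\})\subset\rad$ whenever $\Hom(X,N_\ell)\ne0$. Thus $E_\ell(M)^*$ is a submodule of $\cH^\vee$, and by dimension it is the whole torsion submodule. The quotient is torsion-free over $\C[\theta^{\pm1}]$, hence flat. Its linear dual $\rad$ is therefore injective, and the surjection splits.
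\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $M\in\thick(k)$. Decompose $\pi^*M$ by Proposition \ref{prop:dec}.

\smallskip\noindent\textbf{Step 1}: No horocycle occurs.

A morphism $u:X\to\pi^*M$ from an arc is killed by a homogeneous element of $A$ that vanishes on no singular branch. So it factors through the cone $Z$ of this element on $X$, which is locally free.

Suppose that $N_{(b^-,b)}$ is a summand, after shifting $M$ if necessary. Take $u$ to be induced by a non-zero map $X=(a,b)\to B_{(b^-,b)}$. By \eqref{eq:B} it stays non-zero after composition with every chord $(a',b)\to(a,b)$. Taking more and more full turns shows that $\Hom^*(X,Z)$ is infinite-dimensional. This contradicts Lemma \ref{lem:P}.

\smallskip\noindent\textbf{Step 2}: Construct one morphism to $M$ for each $\tau$-orbit of summands.

Let $N$ represent such an orbit. Suppose first that $\tau^jN\not\cong N$ for all $j\ne0$. Let $N\otimes E\to\pi^*M$ be the inclusion of all copies of $N$. By adjunction it gives a morphism $M_N:=\pi_!N\otimes E\to M$.

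Otherwise $N$ is not compact. By Step 1 and Corollary \ref{cor:per}, we may take $N=N_\ell$ with $\ell$ periodic and $m\ne0$. The section of Lemma \ref{lem:split} is a morphism $\pi_!N_\ell\otimes E_\ell(M)\to M$. Being equivariant, it factors through the cone $M_N:=M(\ell,E_\ell(M))$.

\smallskip\noindent\textbf{Step 3}: The sum $\Phi:\bigoplus_NM_N\to M$ is an isomorphism.

By \eqref{eq:unroll}, the source and target of $\pi^*\Phi$ have the same indecomposable summands with the same finite multiplicities. On each isotypic part, $\pi^*\Phi$ is invertible modulo the radical. The endomorphism rings are local, so $\pi^*\Phi$ is split injective on every finite sum of isotypic parts. For $X\in\cC$ the map $\Hom(X,\pi^*\Phi)$ is therefore injective, and it is bijective by dimension. Hence $\pi^*\Phi$ is an isomorphism, and so is $\Phi$.

\smallskip\noindent\textbf{Step 4}: Identify the summands.

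In the first case of Step 2, $\pi_!N$ is now a summand of $M$. The functor $\Hom(N,-)$ is a retract of $\Hom(N,\pi^*\pi_!-)=\Hom(\pi_!N,\pi_!-)$, so $N$ is compact. It is locally free because $M$ is. By Proposition \ref{prop:dec}, $N=N(\ell,V)$. The cyclic group $G_\ell$ meets $\Gamma$ non-trivially, so $m=0$ and $\pi_!N=M(\ell,V)$.

Thus $M$ is a direct sum of objects $M(\ell,V)$ with $V$ indecomposable. The sum is finite because $M$ is compact.

Finally, the modules $E_\ell(M)$ and the multiplicities of the $\tau$-orbits of loop objects in $\pi^*M$ are additive invariants of $M$. They all vanish only for $M=0$. For $M(\ell,V)$ exactly one of them is non-zero. If $m\ne0$, it is $V$ by \eqref{eq:E}. If $m=0$, it is the orbit of $N(\ell,V)$ with multiplicity one, and $N(\ell,V)$ is the only member of this orbit supported on $\Gamma\ell$. So the objects $M(\ell,V)$ with $V$ indecomposable are indecomposable and pairwise non-isomorphic.
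\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Let $M$ be an indecomposable MCM $\hA$-module that is not locally free. The grading gives an action of $\C^*$ on $\hA$. By (D2), the isomorphism class of $M$ is fixed by some $s\in\C^*$ that is not a root of unity. So there is a linear automorphism $\phi$ of $M$ with $\phi(av)=s^ja\phi(v)$ for $a\in A_j$.

Decompose each $M/\fm^nM$ into generalized eigenspaces of $\phi$. The eigenvalues on $\fm^nM/\fm^{n+1}M$ have the form $s^j\lambda$, with $j\ge n$ and $\lambda$ an eigenvalue on $M/\fm M$. Hence each eigenspace stabilizes, and $M=\prod_\lambda M_\lambda$ with $A_jM_\lambda\subset M_{s^j\lambda}$. Since $M$ is indecomposable, only one coset of $s^\Z$ occurs. So $M$ is the completion of the graded MCM module $\bigoplus_\lambda M_\lambda$.

Completion preserves indecomposability of graded modules, and two indecomposable graded modules have isomorphic completions exactly when they differ by a degree shift \cite{AR}. Together with Propositions \ref{prop:dec} and \ref{prop:auto}, this proves (2), with $M(X)$ the completion of $X$. Part (3) is \eqref{eq:count}.
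\end{proof}

\section{\texorpdfstring{$T_{p,q,\infty}$}{T(p,q,infinity)}-singularities}\label{sec:T}

Let $S=\C[x,y,z]$ and $A=S/(W)$, with $W$ as in \eqref{eq:T}. We make $W$ homogeneous of degree $d$ by setting
\[
(|x|,|y|,d)=\begin{cases}(d/p,\ d/q,\ \operatorname{lcm}(p,q))&q<\infty,\\ (2,1,2p)&p<q=\infty,\\(1,1,3)&p=q=\infty,\end{cases}
\qquad |z|=d-|x|-|y|>0 .
\]
The $a$-invariant is zero. By Eisenbud's theorem \cite{E}, $\cC$ is the category $\MF^\Z(S,W)$ of graded matrix factorizations, and $\tau^d=[2]$.

\subsection{The mirror orbifold}
Write $\PP^1_{p,q,\infty}=\HH/\Delta$, where a point of order $\infty$ is a cusp. Let $K$ be the simple arc from the third special point to itself that separates the other two. Its lifts cut $\HH$ into $p$-gons and $q$-gons. These are bigons for order $2$, and infinite polygons around a cusp for order $\infty$.

Fix a graded lift, also called $K$. Let $\alpha$ and $\beta$ rotate the two adjacent polygons by one side in the positive direction. Then $\alpha\beta$ is parabolic and
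\[
\Delta=\langle\alpha\rangle*\langle\beta\rangle\cong\Z_p*\Z_q,\qquad\Z_\infty:=\Z .
\]

Let $\widetilde\Delta\subset\Aut\cS$ be the group of even lifts of $\Delta$. It is generated by the central element $\Sigma^2$ and the lifts $\tilde\alpha,\tilde\beta$ with rotation numbers $1/p,1/q$. The relations are $\tilde\alpha^p=\Sigma^2$ if $p<\infty$, and $\tilde\beta^q=\Sigma^2$ if $q<\infty$. So
\[
\deg\tilde\alpha=|x|,\qquad\deg\tilde\beta=|y|,\qquad\deg\Sigma^2=d
\]
defines a surjection $\widetilde\Delta\to\Z$. Its kernel $\Gamma$ embeds in $\Delta$ as a torsion-free subgroup of index $d$. Thus $F=\HH/\Gamma$ is a graded surface, and a cyclic cover of $\PP^1_{p,q,\infty}$.

Equivalences of the following kind appear in \cite{AAEKO,CCJ,LU,Ha}. We give a construction that keeps track of the deck group and of individual curves.

\begin{prop}\label{prop:model}
There is a quasi-equivalence $\Psi:\cW(F)\to\MF^\Z(S,W)$ with $\Psi(K)=S/(x,y)$, for which $G=\widetilde\Delta$.
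\end{prop}

\begin{proof}
Cutting $F$ along the $d$ lifts of $K$ gives two disjoint unions of polygons $F_x$ and $F_y$. The polygons are once-punctured if the corresponding order is infinite. By the cosheaf property \cite[Section 3]{HKK}, \cite{DK}, $\cW(F)$ is the homotopy pushout of $\cW(F_x)$ and $\cW(F_y)$ along the category of the $d$ sides. This diagram is
\begin{equation}\label{eq:push}
\MF^\Z(\C[x],x^p)\longleftarrow\MF^\Z(\C,0)\longrightarrow\MF^\Z(\C[y],y^q),
\end{equation}
where all potentials have degree $d$ and the arrows are push-forwards from the origin.

For a $p$-gon this identification is the one in \cite{DK}. The sides are the modules $\C(j)$, and a diagonal cutting off $a$ sides is a shift of $\C[x]/(x^a)$. For a punctured polygon, the arcs to the puncture generate, and their endomorphism algebra is the path algebra of an oriented cycle. They correspond to the modules $\C[x](j)$, and the sides and diagonals are again as above. In both cases the deck transformation of degree one acts as $\tau$.

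Tensoring with $\C[z]$ and pushing forward from $\{y=0\}$, respectively $\{x=0\}$, gives compatible functors from \eqref{eq:push} to $\MF^\Z(S,W)$. They induce $\Psi$, which intertwines the deck transformation with $\tau$ and sends $K$ to $S/(x,y)$.

The Koszul factorization shows that the $\Z/2$-graded endomorphism algebra of $S/(x,y)$ is the Clifford algebra over $\C[z]$ of the part of $W$ quadratic in $x,y$. Its generators $\epsilon_x,\epsilon_y$ are the images of the corners of the two kinds of polygons. Their squares are scalars and their anticommutator is $\pm z$. So the alternating words in $\epsilon_x,\epsilon_y$ form a $\C$-basis. These words are the images of the identity and the chords between lifts of $K$. Hence $\Psi$ is fully faithful on the objects $\tau^jK$. If $q<\infty$, they generate $\cW(F)$.

If $q=\infty$, we also need the arcs $\tau^jL$ to the puncture of $F_y$. The cones of the corners $\tau^jL\to\tau^{j+1}L$ are lifts of $K$. Suppose that $\Psi$ is bijective on $\Hom^*(Z,\tau^jK)$ for all $j$, and let $C_j$ be the cone of
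\[
R\Hom(Z,\tau^jL)\to R\Hom(\Psi Z,\Psi\tau^jL).
\]
Then $C_j\cong C_{j+1}$, so $C_j\cong C_j[2]$. Both Hom complexes have cohomology bounded below. On $F$ this holds because $|x|,|y|,|z|>0$ makes all full turns positive. Therefore $C_j=0$. The same argument works in the first variable, and for $F_x$ if $p=\infty$. So $\Psi$ is fully faithful.

The image contains the degree shifts of $k$ and of the coordinate rings of the singular axes. These split-generate. Indeed, an object is a summand of its Koszul complex on homogeneous elements that kill its stable endomorphisms and cut out the singular locus.

Finally, $\tau N_\ell\cong N_{\tilde f\ell}$ for any $\tilde f\in\widetilde\Delta$ of degree one. Hence $G=\widetilde\Delta$.
\end{proof}

Since $\widetilde\Delta\backslash\cS=\Delta\backslash(\cS/\Sigma^2)$, the $G$-orbits are the oriented geodesics of $\PP^1_{p,q,\infty}$. The periodic ones are the closed geodesics. Theorem \ref{thm:main} now gives both bijections of Theorem \ref{thm:hyp}.

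\subsection{Matrix factorizations arising from closed geodesics}
Oriented primitive closed geodesics are the primitive hyperbolic conjugacy classes of $\Delta$. They correspond to the cyclic words
\[
w=\alpha^{a_1}\beta^{b_1}\cdots\alpha^{a_n}\beta^{b_n},\qquad a_i\in\Z_p\setminus\{0\},\quad b_i\in\Z_q\setminus\{0\},
\]
that are not proper powers and differ from $(\alpha\beta)^{\pm1}$. Extend $a_i,b_i$ periodically to $i\in\Z$. Let $x^{[a]}$ be $x$ raised to the least positive representative of $a$, and $0$ if there is none. Define $y^{[b]}$ in the same way.

Let $U$ have a basis $u_i,v_i$ $(i\in\Z)$, with the $u_i$ of one parity and the $v_i$ of the other. On $S\otimes U$ define $\partial=\partial_x+\partial_y$ by
\begin{equation}\label{eq:partial}
\partial_xu_i=x^{[a_i]}v_i,\quad\partial_xv_i=x^{[-a_i]}u_i,\quad\partial_yv_i=y^{[b_i]}u_{i+1},\quad\partial_yu_{i+1}=y^{[-b_i]}v_i .
\end{equation}
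Then $\partial^2=x^p+y^q+xyh$, where $h=(\partial_x\partial_y+\partial_y\partial_x)/xy$ has polynomial entries and commutes with $\partial$. Therefore
\begin{equation}\label{eq:can}
D_w=\begin{pmatrix}\partial&z+h\\-xy&-\partial\end{pmatrix}\quad\text{on}\quad S\otimes(U\oplus U[1])
\end{equation}
satisfies $D_w^2=W$. This block form is that of Kn\"orrer periodicity for the node $xy=0$, compare \cite{Hi}, and $h$ is an Eisenbud operator.

The translation $\theta:i\mapsto i+n$ commutes with $D_w$. For a local system $V$ put
\[
D(w,V)=D_w\otimes_{\C[\theta^{\pm1}]}V .
\]
This is a matrix factorization of $W$ of size $2n\dim V$.

\begin{thm}\label{thm:can}
Let $\ell$ be the oriented axis of $w$. For a choice of the parity of the $u_i$ that is independent of $w$, and a suitable normalization of the holonomy, $M(\ell,V)\cong D(w,V)$ for all $V$.
\end{thm}

\begin{proof}
The basis of $U$ is arranged along a line, so $D_w$ can be graded and is an object of $\cT^\Z$. By \eqref{eq:push}, an object of $\cT^\Z$ is determined by its restrictions to $F_x$ and $F_y$ together with their identification over the sides. The restrictions are the right adjoints of the functors defining $\Psi$. Up to fixed shifts they are reduction modulo $y$, modulo $x$ and modulo $(x,y)$, followed by forgetting the action of $z$.

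Modulo $y$, the inclusion of $(\C[x]\otimes U,\partial_x)$ in the first summand of \eqref{eq:can} is a morphism of factorizations over $\C[x]$. Its cokernel is contractible, because
\[
z+h:\C[x,z]\otimes U\to(\C[x,z]/\C[x])\otimes U
\]
is bijective. The same holds modulo $x$, and the two inclusions agree modulo $(x,y)$. Thus $D_w$ is glued from $(\C[x]\otimes U,\partial_x)$ and $(\C[y]\otimes U,\partial_y)$ by the identity of $U$.

The first of these is the sum of the rank one factorizations on the pairs $u_i,v_i$. Each is a diagonal of a polygon. By \eqref{eq:hom}, it is the segment that crosses a side $gK$ at $u_i$ and the side $g\alpha^{a_i}K$ at $v_i$. Likewise $v_i,u_{i+1}$ give a segment from a side $g'K$ to $g'\beta^{b_i}K$. The segments join to a line which, up to translation, crosses
\[
K,\quad\alpha^{a_1}K,\quad\alpha^{a_1}\beta^{b_1}K,\quad\dots
\]
This is the axis of $w$. The object $N_\ell$ is glued from the same segments, and the gluing scalars along a line can be normalized to $1$. The parity of $u_i$ fixes the sign of the crossing, and hence the orientation. So $D_w\cong N_\ell$ for a suitable grading.

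The translation by $n$ moves the line by one period. It is therefore an admissible choice of $\theta$, for one of the two generators of $G_\ell$. Since $D_w$ is free over $\C[\theta^{\pm1}]$, the cone $\pi_!D_w\otimes_\theta V$ is $D(w,V)$.
\end{proof}

This completes the proof of Theorem \ref{thm:hyp}.

\begin{example}
Let $p=q=\infty$ and $w=\alpha^a\beta^b$ with $a,b\ge1$ and $(a,b)\ne(1,1)$. For rank one and holonomy $\lambda$, one factor of $D(w,V)$ is
\[
\begin{pmatrix}x^a&z+\lambda x^{a-1}y^{b-1}\\-xy&-\lambda y^b\end{pmatrix}.
\]
Up to rescaling and reordering, this is the family of $2\times2$ factorizations attached to the same loop in \cite[Section 5]{CJKR}.
\end{example}

\section{Higher Embedding Dimension}\label{sec:high}

\begin{lemma}\label{lem:bounded}
Let $\ell$ be periodic, and suppose that $\Sigma^n\ell\in G\ell$ for some $n\ne0$. Then the ranks $b_i$, $i\in\Z$, in the minimal complete resolution of $M(\ell,V)$ are bounded. This cannot happen if $e\ge5$.
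\end{lemma}

\begin{proof}
Put $M=M(\ell,V)$ with $V\ne0$. By \eqref{eq:count}, $\dim\Hom(\pi_!X,M[i])$ is periodic in $i$ for every arc $X$. Arcs generate $\cC$, so $\dim\Hom(k,M[i])$ is bounded. Up to reindexing, these dimensions are the $b_i$.

Let $e\ge5$. The rest is a classical argument, compare \cite{Le}. By (D1), reduction modulo a general system of parameters gives an Artinian Gorenstein ring with Hilbert function $(1,e-2,1)$. The syzygies $\Omega_i$ of the reduced complete resolution are killed by $\fm^2$. None has $k$ as a summand, since $k$ has unbounded Betti numbers. So $\fm\Omega_i$ is the socle of $\Omega_i$, of dimension $b_{i-1}$, and $\Omega_i$ has length $b_i+b_{i-1}$. Counting lengths gives
\[
b_{i+1}+b_{i-1}=(e-2)\,b_i .
\]
This fails where $b_i$ is maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
By the Nielsen-Thurston classification, $f$ fails to be pseudo-Anosov exactly when a non-zero power of it preserves the homotopy class of a closed geodesic. Equivalently, some hyperbolic $\gamma\in\Gamma$ commutes with some $h\in G$ of non-zero degree.

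Let $e=4$, so that $\hA$ is a complete intersection of codimension two. The cone of a general Eisenbud operator on $k$ is non-zero and has bounded Betti numbers. It is therefore $2$-periodic \cite{E}. Applying Theorem \ref{thm:main} to a summand, we find a periodic $\ell$ and $h\in G$ with $h\ell=\Sigma^{2n}\ell$, $n\ne0$.

The element $h$ normalizes $G_\ell$ and fixes both ends of $\ell$ in $\partial\HH$. So $\langle G_\ell,h\rangle\cong\Z^2$. This group is not contained in the free group $\Gamma$, and it meets $\Gamma$ in a non-trivial element with two fixed points. Hence $f$ is not pseudo-Anosov. If $f$ had finite order, $G$ would contain some $\Sigma^n$ with $n\ne0$. By Lemma \ref{lem:bounded}, $k$ would then have bounded Betti numbers, which is false. So $f$ is reducible of infinite order.

Let $e\ge5$, and suppose that $\gamma$ and $h$ commute as above. The group $\langle\gamma,h\rangle\cong\Z^2$ acts by shifts on the gradings $\ell$ of the axis of $\gamma$. The kernel of this action is non-trivial, so $\ell$ is periodic. The kernel is cyclic by Corollary \ref{cor:per}, so the action is non-trivial. This contradicts Lemma \ref{lem:bounded}. Thus $f$ is pseudo-Anosov, and $\cM$ is hyperbolic of finite volume by Thurston's theorem \cite{Th}.

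Oriented primitive closed geodesics of $\cM$ are the conjugacy classes of primitive non-peripheral elements of $G$. An element is peripheral exactly when it fixes a cusp in $\partial\HH$. For a periodic $\ell=(\xi,\eta)$, let $g_\ell$ be the generator of $G_\ell$ attracting towards $\eta$. It has rotation number zero, and it is non-peripheral by Lemma \ref{lem:dyn}. A root of $g_\ell$ also has rotation number zero. It is therefore even, with the same fixed points in $\R$, and lies in $G_\ell$. So $g_\ell$ is primitive.

Conversely, let $g$ be primitive and non-peripheral with $\rot(g)=0$. Every automorphism of the free group $\Gamma$ has at least two periodic points in $\partial\Gamma$ \cite{LL}. The equivariant map $\partial\Gamma\to\partial\HH$ is injective over points that are not cusps. So $g$ has at least two periodic points in $\partial\HH$. By Lemma \ref{lem:dyn} it has one attracting and one repelling fixed point. The geodesics $\ell$ with $g_\ell=g$ thus form one $\Sigma^2$-orbit.

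Hence the closed geodesics in the statement correspond to the $\Sigma^2$-orbits in the set of periodic $G$-orbits. By Lemma \ref{lem:bounded}, $\Sigma^2$ acts freely on this set. Since $\Sigma$ corresponds to $[1]=\Omega^{-1}$, Theorem \ref{thm:main}(1) finishes the proof.
\end{proof}

\appendix

\section{Decomposition of Locally Finite Objects}\label{app:dec}

We prove Proposition \ref{prop:dec}. For compact objects it recovers the classification in \cite{HKK}.

Let $T$ be an ideal triangulation of $F$, and let $\Lambda_T\subset\cC$ be the full subcategory on its edges with all their gradings. It is the path category of a quiver whose arrows are the corners, modulo the products of two consecutive corners of a triangle. So it is a string algebra in the sense of \cite{CB}. Put $H_T(N)=\Hom(-,N)|_{\Lambda_T}$. The edges generate, so $H_T$ detects isomorphisms.

The ends of the tree dual to the lifted triangulation are the points of $\partial\HH$, with each cusp doubled. Thus doubly infinite words for $\Lambda_T$, up to shift and reversal, correspond to $\Gamma$-orbits in $\hS$. A word is periodic exactly when $\Gamma_\ell\ne1$. By \eqref{eq:B}, $H_T(N_\ell)$ has one basis vector for each edge crossed by $\ell$, and it is the module of the corresponding word. Consequently $H_T(N(\ell,V))$ is a finite-dimensional band module.

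\begin{lemma}\label{lem:rec}
Let $N'$ be a direct sum of objects $N_\ell$ and loop objects. If $H_T(N)\cong H_T(N')$, then $N\cong N'$. Loop objects are compact.
\end{lemma}

\begin{proof}
Consider a doubly infinite word, with edges $K_i$ ordered from left to right and corners $c_i$ between $K_i$ and $K_{i+1}$. Its module has generators $v_i$ and one relation $r_i$ for each letter, equal to $v_ic_i-v_{i+1}$ or to $v_{i+1}c_i-v_i$. We claim that these relations are free.

Suppose that $\sum r_ip_i=0$ is a finite sum, with $i$ minimal such that $p_i\ne0$. The coefficient of $v_i$ forces $r_i=v_ic_i-v_{i+1}$ and $c_ip_i=0$. So $r_ip_i$ contributes to $v_{i+1}$ a non-zero combination of paths that enter $K_{i+1}$ from the left. To cancel it we must have $r_{i+1}=v_{i+2}c_{i+1}-v_{i+1}$, with $p_{i+1}$ equal to that combination. Then $c_{i+1}p_{i+1}$ is a non-zero combination of paths that enter $K_{i+2}$ from the left. This continues forever, a contradiction.

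For a periodic word, the module and this resolution are free over $\C[\theta^{\pm1}]$. Tensoring with $V$ gives a resolution of length one of the band module by finitely generated projectives.

Hence $H_T(N')$ has a projective resolution of length one. Realize it by a morphism between sums of edges, with cone $C$. Any isomorphism $H_T(C)\to H_T(N)$ lifts to a morphism $C\to N$, which is then an isomorphism. So $N\cong C\cong N'$. For a loop object, $C$ is compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
We use \cite[Theorems 1.1, 1.2 and 1.4]{CB}. A pointwise finite-dimensional module over a string algebra is a direct sum of string modules and finite-dimensional band modules, with unique multiplicities. These modules are indecomposable, and they determine their word and, for bands, the module $V$.

Apply this to $H_T(N)$ for $N$ locally finite. This module is exact along each triangle, and so are its summands. Exactness fails at an end of a word. So all the words are doubly infinite, and Lemma \ref{lem:rec} gives the decomposition.

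An endomorphism of an indecomposable pointwise finite-dimensional module has a single eigenvalue. As $H_T$ detects isomorphisms, the summands have local endomorphism rings with residue field $\C$.

If $N_\ell$ is compact, it is a summand of one of the arcs in its defining homotopy colimit, so it is that arc. Finally, $H_T$ is finite-dimensional on loop objects and infinite-dimensional on arcs. Lemma \ref{lem:P} gives the last assertion.
\end{proof}

\section{The Degree Shift is a Mapping Class}\label{app:auto}

We prove Proposition \ref{prop:auto}; compare \cite{Op}.

By Proposition \ref{prop:dec}, $\tau$ permutes the arcs. By Lemma \ref{lem:cross}, it preserves the absence of crossings. So it takes the edges of $T$ to the same number of distinct, simple, pairwise disjoint arcs. These form an ideal triangulation $T'$. Choosing a grading on each edge of $T$, we obtain an isomorphism $\tau:\Lambda\to\Lambda'$ between the graded endomorphism algebras of $T$ and $T'$.

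Let $H$ be the path algebra of the quiver whose vertices are the \emph{ends} of the edges of $T$ and whose arrows are the corners. This quiver has one oriented cycle for each puncture. We have $\Lambda\subset H$, where the identity of an edge is the sum of the idempotents of its two ends. The arrow ideal $J$ of $H$ is the span of the chords in $\Lambda$. It is spanned by the non-isomorphisms between edges, so $\tau(J)=J'$.

We claim that $H\cong\End_\Lambda(J)$ by left multiplication, with $J$ viewed as a right module. The sum $\omega$ of the arrows is a non-zero-divisor and $J=\omega H=H\omega$. If $\phi:J\to J$ is $\Lambda$-linear, then for $v\in J$ and $h\in H$,
\[
\phi(vh)\,\omega=\phi(vh\omega)=\phi(v)\,h\omega .
\]
So $\phi$ is $H$-linear, and the claim follows. Hence $\tau$ extends to a graded isomorphism $H\to H'$.

Full turns have positive degree, so $H'_0$ is finite-dimensional with radical $J'_0$. The images of the vertex idempotents of $H$ are therefore conjugate to those of $H'$ by an element of $1+J'_0\subset\Lambda'$. This conjugation does not change isomorphism classes of graded $\Lambda'$-modules. After it, $\tau$ sends vertices to vertices. There is at most one path of a given degree between two vertices, so $\tau$ also sends each arrow to a non-zero multiple of an arrow.

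We have obtained a bijection between the ends of edges of $T$ and of $T'$. It preserves their pairing into edges, their cyclic order at each puncture, and the degrees of the corners. This is an isomorphism of ribbon graphs, so it is induced by an orientation-preserving homeomorphism $f$ of $F$.

Lift $f$ to $\tilde f\in\Aut\cS$ so that $\rho_!\tilde fK\cong\tau\rho_!K$ for one graded lifted edge $K$. The degrees of corners are preserved, so the same holds for all such edges. For $\gamma\in\Gamma$, the element $\tilde f\gamma\tilde f^{-1}$ lifts a deck transformation and preserves the image of each graded edge in $\cC$. It therefore lies in $\Gamma$.

Finally, $H_{T'}(\tau N)$ is the transport of $H_T(N)$ along $\Lambda\cong\Lambda'$. This takes the word of $\ell$ to the word of $\tilde f\ell$ and rescales the arrows. Rescaling does not change the module of a word, and it multiplies the holonomy of a band module by a scalar. Lemma \ref{lem:rec}, applied to $T'$, completes the proof. \qed

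\end{document}
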